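\documentclass[12pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{defi}{Definition}[section]
\newtheorem{rema}{Remark}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\auth}{\textsc}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\GO}{\mathcal{O}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\lam}{\lambda}
\newcommand{\gam}{\gamma}
\newcommand{\tr}{\widetilde r}
\newcommand{\tlam}{\widetilde\lambda}
\newcommand{\conv}{\operatorname{conv}}

\begin{document}
\title{Nonlinear hyperbolic systems:\\
Front tracking with optimal complexity\\
and the number of waves in a Riemann fan}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
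We consider strictly hyperbolic systems of $N$ equations in one space variable, in conservative form or not. First, we prove that a small wave fan of a nondegenerate system contains at most $N+1$ waves, that this bound is attained, and that the number of waves is also bounded for every real-analytic system. Second, and this is our main result, we construct a front tracking scheme without artificial fronts for an arbitrary strictly hyperbolic system. For initial data with small total variation $V$, located in $[-L,L]$, it uses $\GO(n)$ fronts and $\GO(n^2)$ interactions, and its $L^1$ error up to time $T$ is $\GO((VL+V^2T)/n)$. The constants depend on the system only, and these orders are optimal. With $\GO(n\log n)$ fronts, a single approximation satisfies the error bound for all $T$.
\end{abstract}

\section{Introduction}

This paper concerns the number of waves needed to describe, exactly or approximately, solutions with small total variation of a strictly hyperbolic system
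\begin{equation}\label{sys}
\del_t u+A(u)\,\del_x u=0,\qquad u=u(t,x)\in\RR^N .
\end{equation}
The characteristic fields need not be genuinely nonlinear, and $A$ need not be a Jacobian matrix.

Front tracking goes back to \auth{Dafermos} \cite{Dafermos} for scalar equations. In that case \auth{Lucier} \cite{Lucier} proved that $\GO(n)$ fronts give an $L^1$ error $\GO(1/n)$. The method was extended to systems with genuinely nonlinear or linearly degenerate fields by \auth{DiPerna} \cite{DiPerna}, \auth{Bressan} \cite{Bressan1} and \auth{Risebro} \cite{Risebro}, and to general systems by \auth{Glass and LeFloch} \cite{GL} and \auth{Ancona and Marson} \cite{AM1}.

For $N\geq3$, an interaction generally emits more fronts than it receives. The above schemes avoid a blow-up by removing weak waves or turning them into artificial fronts. In \cite{Bressan2,GL}, an accuracy $\eps$ is then reached by controlling about $\log(1/\eps)$ generations of fronts, and the degree in $1/\eps$ of the bound on their number grows with the generation. This proves convergence, but gives no polynomial bound on the cost. We know of no such bound for general $N$, even under genuine nonlinearity.

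The best relation between cost and error that we know for general systems is the one for the scheme of \auth{Glimm} \cite{Glimm}: with $\GO(n^2)$ Riemann problems, the error is $o(n^{-1/2}\log n)$. It is due to \auth{Bressan and Marson} \cite{BrM} for genuinely nonlinear or linearly degenerate fields. For general flux, see \auth{Ancona and Marson} \cite{AM2} and \auth{Modena and Bianchini} \cite{MB}, and see \auth{Baitenov and Modena} \cite{BaM} for recent work on the quadratic functionals involved. For finite difference schemes such as Godunov's, convergence itself is not known in general \cite{Bressan3}.

Our main result (Theorem~\ref{main}) is that Lucier's rate holds for every strictly hyperbolic system. For data with small variation $V$ located in $[-L,L]$, we obtain
$$
\GO(n)\ \text{fronts},\qquad \GO(n^2)\ \text{interactions},\qquad
L^1\text{ error on }[0,T]\ \lesssim\ \frac{VL+V^2T}{n}.
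$$
This turns the convergence theorem of \cite[Section~5]{GL} into a sharp quantitative statement. The number of local problems that guarantees an accuracy $\eps$ drops from about $\eps^{-4}$, for the Glimm scheme, to $\eps^{-2}$. No piecewise constant approximation has better orders in general (Proposition~\ref{optimal}). If one approximation is to serve for all $T$ at once, we lose a factor $\log n$ in the number of fronts; we do not know whether this loss is necessary.

In our scheme, the waves created at an interaction stay attached to a physical front, as a {\sl defect}. When this front crosses a $k$-front, it hands over the $k$-component of its defect, so that no front has to be created. We maintain a mesh of fronts of each family, possibly of zero strength, with spacing $h\approx1/n$. A defect therefore lives for a time $\GO(h)$. The total amount of defect ever produced is $\GO(V^2)$, and so the resulting error is $\GO(hV^2)$.

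The idea of attaching weak waves to other fronts is not new. It appears in the composite waves of \auth{Amadori, Baiti, Corli and Dal Santo} \cite{ABCD}, for a two-phase model, and in the ``passengers'' of \auth{Bhatnagar and Young} \cite{BY}. The general convergence theorem of \cite{BY} allows large data, but assumes a total variation bound and the smallness of the heavy passengers. Our contribution is the combination of the hand-over rule with the mesh, and the estimates that result. From \cite{GL} we take the use of wave packets as fronts, the {\sl inner speed variation}, and the functional that counts splittings. Our interaction potential modifies the one of \auth{Bianchini} \cite{Bianchini1}, and the error is measured with the semigroup of \auth{Bianchini and Bressan} \cite{BB}.

We also sharpen the result of \cite{GL} on the Riemann problem. Following \auth{Liu} \cite{Liu} and \auth{Iguchi and LeFloch} \cite{IL}, Glass and LeFloch showed that the Riemann solutions of a {\sl nondegenerate} system contain finitely many waves. We find the sharp number for small data, namely $N+1$ per family. Our hypothesis is weaker and holds for all real-analytic systems (Theorem~\ref{count}).

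Section~\ref{S2} treats the Riemann problem. Section~\ref{S3} contains the local estimates needed for the scheme. Section~\ref{S4} defines the scheme and proves the main result and its optimality; it does not use Theorem~\ref{count}.

\section{Riemann problem for systems of finite order}\label{S2}

\subsection{Notation}

The matrix $A(u)$ is smooth near $u=0$, with real eigenvalues $\lam_1<\dots<\lam_N$. After a linear change of unknown, $A(0)$ is diagonal. We write $w=\sum_k w^ke_k$ and $|w|=\sum_k|w^k|$, and we normalize the right eigenvectors by $r_j^j=1$. Unless stated otherwise, constants depend on $A$ only.

We recall the Riemann solver of \cite{Bianchini2,BB}, in the normalization of \cite[Section~3]{GL}. A center manifold of viscous traveling waves provides maps $\tr_j(u,v,\sigma)$ and $\tlam_j(u,v,\sigma)$ near $(0,0,\lam_j(0))$. They have any prescribed finite smoothness on a small enough neighborhood, and
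\begin{equation}\label{cm}
\tr_j^{\,j}=1,\quad \tr_j(u,0,\sigma)=r_j(u),\quad \tlam_j(u,0,\sigma)=\lam_j(u),\quad
|\del_\sigma\tr_j|+|\del_\sigma\tlam_j|\lesssim|v| .
\end{equation}
Let $u_-$ and $s>0$ be small. For a continuous curve $\gam=(u,v,\sigma)$ on $[0,s]$, set
$$
f(\tau)=\int_0^\tau\tlam_j(\gam),\qquad
\Tcal\gam=\Big(u_-+\int_0^\tau\tr_j(\gam),\ \ f-\conv_{[0,s]}f,\ \ (\conv_{[0,s]}f)'\Big).
$$
We use the following standard facts on convex envelopes, where $s<s'$ (see \cite[Section~3]{GL}):
\begin{equation}\label{env}
\begin{gathered}
\|(\conv f)'-(\conv g)'\|_\infty\leq\|f'-g'\|_\infty,\\
\|(\conv_{[0,s']}f)'-(\conv_{[0,s]}f)'\|_{L^\infty(0,s)}\lesssim\|f''\|_\infty(s'-s).
\end{gathered}
\end{equation}
By \eqref{cm} and \eqref{env}, $\Tcal$ is a contraction on the curves with values in a small box around $(0,0,\lam_j(0))$, for the norm $\|u\|_\infty+\|v\|_\infty+\kappa\|\sigma\|_\infty$ with $\kappa$ small and fixed. We call its fixed point $\gam^\star$ the {\bf profile} of strength $s$ issuing from $u_-$. Every curve in the box satisfies
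\begin{equation}\label{res}
\|\gam-\gam^\star\|_\infty\lesssim\|\gam-\Tcal\gam\|_\infty .
\end{equation}
Profiles are uniformly Lipschitz continuous \cite[Section~3]{GL}. They are characterized by $u(0)=u_-$ and
\begin{equation}\label{ode}
\begin{gathered}
u'=\tr_j(\gam),\qquad v'=\tlam_j(\gam)-\sigma,\qquad v\geq0,\qquad v(0)=v(s)=0,\\
\sigma\text{ is nondecreasing, and locally constant on }\{v>0\}.
\end{gathered}
\end{equation}
The zeros of $v$ are the {\bf contact points}. By \eqref{ode}, the part of a profile between two contact points is again a profile.

For $s<0$ we use the same construction on $[0,|s|]$, with $-\tr_j(u,-v,\sigma)$ and $\tlam_j(u,-v,\sigma)$ in place of $\tr_j$ and $\tlam_j$. The two signs are thus symmetric. In both cases we write $\sigma_j(\tau;s,u_-)$ for the last component of the profile, and
$$
\psi_j(s;u_-)=u(|s|),\qquad \vartheta_j(s;u_-)=\sigma(|s|)-\sigma(0)
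$$
for the {\bf wave curve} and the {\bf inner speed variation}. For $s=0$ the profile is the point $(u_-,0,\lam_j(u_-))$. Note that
\begin{equation}\label{basic}
(\psi_j(s;u_-)-u_-)^j=s,\qquad \sigma_j(\tau;s,u_-)=\lam_j(u_-)+\GO(|s|).
\end{equation}
The {\bf $j$-wave fan} from $u_-$ to $\psi_j(s;u_-)$ takes the value $u(\tau)$ at $x/t=\sigma(\tau)$. Every Riemann problem with small data is solved by $N$ successive fans.

\subsection{Number of waves in a fan}

A fan {\bf has at most $p$ waves} if $[0,|s|]$ is the union of at most $p$ intervals, on each of which either $\sigma$ is constant (a discontinuity), or $v=0$ and $\sigma$ is strictly increasing (a rarefaction). As in \cite{GL}, set $\pi_j^{(k)}=(r_j\cdot\nabla)^k\lam_j$. The system is {\bf nondegenerate} if, for each $j$, the functions $\pi_j^{(1)},\dots,\pi_j^{(N+1)}$ have no common zero.

\begin{defi}
The $j$-field has {\bf order at most $p$}, where $p\geq1$, if near the origin
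$$
|\pi_j^{(p+1)}|\leq K\sum_{k=1}^p|\pi_j^{(k)}|\quad\text{for some constant }K.
$$
\end{defi}

Another normalization of $r_j$ changes the $\pi_j^{(k)}$ by an invertible triangular matrix, and affects neither notion.

\begin{theorem}\label{count} {\rm (Number of waves in a fan.)}
If the $j$-field has order at most $p$, then every $j$-wave fan with $|u_-|$ and $|s|$ small enough has at most $p$ waves. In particular, for Riemann data near the origin:

1. If the system is nondegenerate, each fan has at most $N+1$ waves. For every $N$ there is a nondegenerate system of conservation laws for which this bound is attained arbitrarily near the origin.

2. If $A$ is real-analytic, the number of waves is bounded independently of the data.
\end{theorem}

The neighborhood depends here on higher derivatives of $A$. This is unavoidable, since a scalar flux with a given $C^2$ norm may have any number of inflection points in a given interval.

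If $\pi_j^{(p)}(0)\neq0$, the order is at most $p$, which gives the bound in part 1. If $A$ is analytic, the germs $\pi_j^{(k)}$ generate an increasing chain of ideals in the Noetherian ring of convergent power series. Hence some $\pi_j^{(p+1)}$ lies in the ideal of the previous ones, which gives part 2. It remains to prove the general bound and to give the example.

\subsection{Proof of the upper bound}

We drop the index $j$, take $s>0$, and take $\tr,\tlam$ of class $C^{p+2}$.

{\it Step 1.} On functions of $(u,v,\sigma)$, let $X=\tr\cdot\nabla_u+(\tlam-\sigma)\del_v$. Set $Z_k=X^k\tlam$ and $\zeta_k(u)=Z_k(u,0,\lam(u))$. By \eqref{cm}, $\zeta_1=\pi^{(1)}$ and
$$
r\cdot\nabla\zeta_k=\zeta_{k+1}+(\del_\sigma Z_k)(u,0,\lam(u))\,\pi^{(1)} .
$$
By induction, for $k\leq p+1$, the function $\zeta_k-\pi^{(k)}$ is a combination of $\pi^{(1)},\dots,\pi^{(k-1)}$ with $C^{p+2-k}$ coefficients. The hypothesis thus gives $|\zeta_{p+1}|\lesssim\sum_{k=1}^p|\zeta_k|$. Since $|\sigma-\lam(u)|\lesssim|v|+|\tlam-\sigma|$, we deduce
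\begin{equation}\label{Z}
|Z_{p+1}|\lesssim\sum_{k=1}^p|Z_k|+|v|+|\tlam-\sigma| .
\end{equation}

{\it Step 2.} Let $\gam$ be a profile and $z_k=Z_k\circ\gam$. As $v\sigma'=0$ almost everywhere, \eqref{cm} shows that $f''=z_1$. Almost everywhere on $\{v=0\}$ we have $v''=0$, that is $\sigma'=z_1$, while $\sigma'=0$ elsewhere. Hence
\begin{equation}\label{chain}
z_k'=z_{k+1}+c_k(\tau)\,z_1,\qquad 1\leq k\leq p,
\end{equation}
with uniformly bounded measurable coefficients $c_k$. Moreover, $\sigma$ takes its values in the range of $f'$, so that $|v|+|v'|\lesssim\|z_1\|_\infty$. With $z=(z_1,\dots,z_p)$, \eqref{Z} yields $\|z_{p+1}\|_\infty\lesssim\|z\|_\infty$.

{\it Step 3.} We claim that either $z_1\equiv0$ or $z_1$ has at most $p-1$ zeros. We use a factorization in the manner of \auth{P\'olya} \cite{Polya}. Write \eqref{chain} as $z'=\mathsf Mz+z_{p+1}e_p$, and let $\Phi'=\mathsf M\Phi$, $\Phi(0)=\mathrm{Id}$. For small $s$, $\Phi$ is close to the identity. So $\Phi=\mathsf{LU}$, where $\mathsf L$ is lower triangular with unit diagonal, $\mathsf U$ is upper triangular, and both are uniformly Lipschitz and close to the identity. Then $y=\mathsf L^{-1}z$ satisfies $y'=\mathsf By+z_{p+1}e_p$, where
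$$
\mathsf B=\mathsf L^{-1}\mathsf{ML}-\mathsf L^{-1}\mathsf L'=\mathsf U'\mathsf U^{-1}.
$$
By the first expression, $\mathsf B$ has ones on the superdiagonal and zeros above it. By the second, it is upper triangular. Therefore $y_1=z_1$ and, with bounded coefficients $b_k$,
$$
y_k'=b_ky_k+y_{k+1}\quad(k<p),\qquad y_p'=b_py_p+z_{p+1}.
$$
Rolle's theorem, applied to $e^{-\int b_k}y_k$, gives a zero of $y_{k+1}$ between any two zeros of $y_k$. If $z_1$ has $p$ zeros, every $y_k$ thus vanishes somewhere. Then $\|y\|_\infty\lesssim s\|y\|_\infty$, and $y\equiv0$ for small $s$. This proves the claim.

{\it Step 4.} If $f''\equiv0$, the fan is a single discontinuity. Otherwise $[0,s]$ is the union of at most $p$ maximal intervals of strict convexity or strict concavity of $f$. No contact point is interior to a concavity interval. Each component of $\{v>0\}$ contains a point where $f''=v''<0$, and hence contains the interior of a concavity interval. So there are no more components than concavity intervals. Also, no component lies inside a convexity interval, so the contact points in a convexity interval form a connected set. On that set $\sigma=f'$ is strictly increasing. Altogether the fan has at most $p$ waves. \qed

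\subsection{The bound is attained}

We use a triangular flux of the type considered in \cite[Section~2]{GL}. For $u=(w_1,\dots,w_{N-1},y)$ let
$$
F_k=(k-N)w_k+w_k^2\quad(k<N),\qquad F_N=y^{N+2}+\sum_{k=1}^{N-1}w_k\,y^{k+1}.
$$
The first $N-1$ fields are genuinely nonlinear and $\pi_N^{(N+1)}=(N+2)!$, so the system is nondegenerate. Its $N$-fans are those of the scalar flux $F_N(w,\cdot)$ with $w$ frozen. Any monic polynomial $g$ of degree $N+2$ takes this form, up to affine terms, after a translation and the scaling $\kappa^{N+2}g(y/\kappa)$. The corresponding states tend to the origin as $\kappa\to0$.

Write $N+2=2k+\nu$ with $\nu\in\{0,1\}$, and take
$$
g(y)=y^\nu\prod_{i=1}^k(y-i)^2+\eta y^2\quad\text{on }[0,k+1],
$$
with $\eta>0$ small. For $i=1,\dots,k$ we have $g''(i)>0$, and $g$ exceeds its tangent at $i$ by at least $\eta(y-i)^2$. So $g$ equals its convex envelope near $i$. On the other hand, $g$ is not convex on $(i,i+1)$ for $1-\nu\leq i\leq k-1$. The fan therefore has $k$ rarefactions and $k-1+\nu$ shocks, that is, $N+1$ waves. This completes the proof of Theorem~\ref{count}. \qed

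\section{Estimates on wave curves and inner speed variation}\label{S3}

\subsection{Statement of the estimates}

From now on, only strict hyperbolicity is assumed. The next two propositions are variants of estimates in \cite{Bianchini1} and \cite[Section~3]{GL}. We prove them in the form that we need. All states and strengths are $\GO(\delta)$ with $\delta$ small, and $\Delta_j(s;u)=\psi_j(s;u)-u$.

\begin{proposition}\label{lip} {\rm (Dependence on the data.)}
For $0\leq\tau\leq\min(|s|,|s'|)$,
\begin{align}
|\Delta_j(s';u')-\Delta_j(s;u)-(s'-s)e_j|&\lesssim\delta|s'-s|+|s||u'-u|,\label{L1}\\
|\sigma_j(\tau;s',u')-\sigma_j(\tau;s,u)|&\lesssim|s'-s|+|u'-u|,\label{L2}\\
|\vartheta_j(s';u')-\vartheta_j(s;u)|&\lesssim|s'-s|+|s||u'-u|.\label{L3}
\end{align}
\end{proposition}

\begin{proposition}\label{merge} {\rm (Two fans of the same sign.)}
Let $s_1s_2\geq0$, $s=s_1+s_2$ and $u_m=\psi_j(s_1;u_l)$. Let $\sigma^\sharp$ be the concatenation on $[0,|s|]$ of $\sigma^{(1)}=\sigma_j(\cdot;s_1,u_l)$ and $\sigma^{(2)}=\sigma_j(\cdot;s_2,u_m)$. There is an interval $B\subset[0,|s|]$ with the following property. If $\bar\sigma$ denotes $\sigma^\sharp$ replaced on $B$ by its mean over $B$, and
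$$
I=\int_B\int_B|\sigma^\sharp(\tau)-\sigma^\sharp(\tau')|\,d\tau d\tau',
$$
then
\begin{gather}
|\psi_j(s;u_l)-\psi_j(s_2;u_m)|+\|\sigma_j(\cdot;s,u_l)-\bar\sigma\|_{L^1}\lesssim I,\label{M1}\\
\vartheta_j(s;u_l)\leq\max\big(\vartheta_j(s_1;u_l),\vartheta_j(s_2;u_m)\big)+\big(\sigma^{(2)}(0)-\sigma^{(1)}(0)\big)_++\GO(I).\label{M2}
\end{gather}
\end{proposition}

\subsection{Proof of the estimates}

\begin{proof}[Proof of Proposition~\ref{lip}]
We first move the left state from $u_-$ to $u_-+w$, with $s>0$ fixed. Let $\gam=(u,v,\sigma)$ be the profile from $u_-$. Put $c=\lam_j(u_-+w)-\lam_j(u_-)$ and $\check\gam=(u+w,v,\sigma+c)$. The function $\tlam_j-\lam_j(u)$ is $v$ times a Lipschitz function, and $|v|+|u-u_-|\lesssim s$. Hence
$$
\tlam_j(\check\gam)=\tlam_j(\gam)+c+\GO(s|w|),\qquad \tr_j(\check\gam)=\tr_j(\gam)+\GO(|w|).
$$
Adding $c\tau$ to $f$ adds $c$ to $(\conv f)'$ and leaves $f-\conv f$ unchanged. By \eqref{env} and \eqref{res}, the profile from $u_-+w$ is thus $\check\gam+\GO(s|w|)$. This gives the three estimates when $s=s'$.

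Next fix the left state and let $0\leq s<s'$. By \eqref{env}, the restriction of the longer profile to $[0,s]$ is a fixed point of $\Tcal$ up to $\GO(s'-s)$. So the two profiles differ by $\GO(s'-s)$ on $[0,s]$. Integrating the equation for $u$, we see that their $u$-components differ by $\GO(s(s'-s))$. On $[s,s']$ we use $\tr_j=e_j+\GO(\delta)$ and the Lipschitz continuity of $\sigma$. This gives the three estimates again. For strengths of opposite signs, we pass through $s=0$ and use \eqref{basic}.
\end{proof}

\begin{lemma}\label{comp} {\rm (Comparison of speeds.)}
Let $\gam,\widetilde\gam$ be translates of $j$-profiles of the same sign, both defined on $[a,b]$ with $a<b$. If $v(a)=0$ and $\widetilde v(b)=0$, then $\sigma\leq\widetilde\sigma+\GO(1)\|u-\widetilde u\|_{L^\infty(a,b)}$ on $[a,b]$.
\end{lemma}

\begin{proof}
Let $\tau\in(a,b)$ with $\kappa:=\sigma(\tau)-\widetilde\sigma(\tau)>0$. Let $a'$ be the last zero of $v$ in $[a,\tau]$ and $b'$ the first zero of $\widetilde v$ in $[\tau,b]$. By \eqref{ode}, $\sigma\geq\sigma(\tau)$ and $\widetilde\sigma\leq\widetilde\sigma(\tau)$ on $[a',b']$. As $|\del_\sigma\tlam_j|\leq1/2$, the function $y=v-\widetilde v$ satisfies there
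$$
y'\leq C|y|+C\|u-\widetilde u\|_\infty-\kappa/2,\qquad y(a')\leq0\leq y(b').
$$
Suppose that $\kappa>2C\|u-\widetilde u\|_\infty$. Then $y'<0$ at every zero of $y$, which is impossible if $a'<b'$. If $a'=b'=\tau$, both $v$ and $\widetilde v$ have an interior minimum $0$ at $\tau$. Then $y(\tau)=y'(\tau)=0$, again a contradiction. The endpoints follow by continuity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{merge}]
We may assume $s_1,s_2>0$. Let $(u,v,\sigma)$ be the profile of strength $s$ from $u_l$. Let $(u^\sharp,v^\sharp,\sigma^\sharp)$ be the concatenation of the two given profiles, and put $e=\|u-u^\sharp\|_\infty$. Let $a$ be the last zero of $v$ in $[0,s_1]$ and $b$ its first zero in $[s_1,s]$. On $B=[a,b]$, $\sigma$ equals a constant $\kappa$. Put $J=\int_B|\sigma^\sharp-\kappa|$.

Lemma~\ref{comp} gives $\sigma\leq\sigma^\sharp+\GO(e)$ on $[0,s_1)$ and on $(b,s]$. It also gives $\sigma^\sharp\leq\sigma+\GO(e)$ on $[0,a)$ and on $(s_1,s]$. Thus
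\begin{equation}\label{out}
|\sigma-\sigma^\sharp|\lesssim e\quad\text{outside }B.
\end{equation}
Set $y=v-v^\sharp$ and $\rho=e+|y|+v^\sharp|\sigma-\sigma^\sharp|$. By \eqref{cm} and \eqref{ode},
$$
(u-u^\sharp)'=\GO(\rho),\qquad y'=\sigma^\sharp-\sigma+\GO(\rho),\qquad y(0)=y(s)=0 .
$$
Gronwall's lemma, used from both ends, gives $|y|\lesssim se$ on $[0,a]\cup[b,s]$ and $|y|\lesssim se+J$ on $B$. Also $v^\sharp\lesssim|B|$ on $B$, because $v^\sharp(s_1)=0$. Hence $e\lesssim\int_0^s\rho\lesssim se+|B|J$, and so $e\lesssim|B|J$.

Let $\mu$ be the mean of $\sigma^\sharp$ over $B$. Integrating the equation for $y$ over $B$, we get $|B||\mu-\kappa|\lesssim|B|J$. It follows that $\|\sigma-\bar\sigma\|_{L^1}\lesssim|B|J$ and that
$$
I\geq|B|\int_B|\sigma^\sharp-\mu|\geq|B|\big(J-|B||\mu-\kappa|\big)\geq\tfrac12|B|J .
$$
This proves \eqref{M1} and $e\lesssim I$.

If $b=s$, then $\vartheta_j(s;u_l)=\sigma(a)-\sigma(0)\leq\vartheta_j(s_1;u_l)+\GO(e)$ by \eqref{out}. The case $a=0$ is symmetric. In the remaining case, \eqref{out} gives
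$$
\vartheta_j(s;u_l)=\sigma^{(2)}(s_2)-\sigma^{(1)}(0)+\GO(e)=\vartheta_j(s_2;u_m)+\sigma^{(2)}(0)-\sigma^{(1)}(0)+\GO(e).
$$
This proves \eqref{M2}.
\end{proof}

\section{An approximation scheme of optimal complexity}\label{S4}

\subsection{Main result}

By \cite{BB}, the vanishing viscosity limits of \eqref{sys}, with the identity viscosity matrix, form a semigroup $\Scal_t$. Its domain contains all functions with small total variation that vanish at $-\infty$, and
$$
\|\Scal_tw-\Scal_{t'}w'\|_{L^1}\lesssim\|w-w'\|_{L^1}+|t-t'| .
$$
It has finite speed of propagation and solves Riemann problems as in Section~\ref{S2}. For conservative systems, its trajectories are the entropy solutions.

\begin{theorem}\label{main} {\rm (Front tracking with optimal complexity.)}
For every smooth, strictly hyperbolic system \eqref{sys} there are constants $c,C>0$ with the following property. Let $u_0$ vanish for $x<-L$ and be constant for $x>L$, where $L>0$. Assume $0<V:=TV(u_0)\leq c$, and let $n\geq1$ be an integer.

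1. For every $T>0$, the scheme below produces a piecewise constant function $u^n$, with at most $Cn$ fronts and $Cn^2$ interactions in all, such that
$$
\sup_{0\leq t\leq T}\|u^n(t)-\Scal_tu_0\|_{L^1(\RR)}\leq C\,\frac{VL+V^2T}{n}.
$$

2. With another choice of mesh, it produces at most $Cn\log(n+1)$ fronts and $Cn^2\log^2(n+1)$ interactions in the whole half-plane $t\geq0$, and
$$
\|u^n(t)-\Scal_tu_0\|_{L^1(\RR)}\leq C\,\frac{VL+V^2t}{n}\qquad\text{for all }t\geq0 .
$$

In both cases $u^n$ has no artificial fronts, $TV(u^n(t))\leq CV$, and $\|u^n(t)-u^n(t')\|_{L^1}\leq CV|t-t'|$.
\end{theorem}

Every application of one of the rules below counts as an interaction, and a front keeps its identity when it crosses another one.

\begin{rema}\rm
For arbitrary data with $u_0(-\infty)=0$ and $TV(u_0)\leq c$, we may freeze $u_0$ outside $[-L,L]$, setting it to $0$ on the left. With $L=\sqrt n$, part 2 and the finite speed of propagation give convergence in $L^1_{loc}$. Unlike the strength of the artificial fronts in \cite{GL}, our total defect is shown to be small in time average, not at each instant. This is all that the error estimate requires.
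\end{rema}

\subsection{Front tracking approximations}

At each time the approximation is described by a finite ordered list of {\bf fronts}. A front $\alpha$ has a position $x_\alpha$, a family $j_\alpha\in\{1,\dots,N\}$, and two states $u_\alpha^\pm$, which may be equal. Positions are nondecreasing along the list. The right state of a front is the left state of the next, and the leftmost state is $0$. With $j=j_\alpha$, the {\bf strength} and the {\bf defect} of $\alpha$ are
$$
s_\alpha=(u_\alpha^+-u_\alpha^-)^{j},\qquad d_\alpha=u_\alpha^+-\psi_{j}(s_\alpha;u_\alpha^-)\in\RR^N .
$$
By \eqref{basic}, $d_\alpha^{\,j}=0$. We write $\sigma_\alpha=\sigma_j(\cdot;s_\alpha,u_\alpha^-)$, $\vartheta_\alpha=\vartheta_j(s_\alpha;u_\alpha^-)$ and $m_\alpha=|s_\alpha|+|d_\alpha|$. The front travels with speed $\dot x_\alpha=\sigma_\alpha(0)$. Let $\Lambda$ be a strict upper bound for the absolute values of all speeds.

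Set $\eps=V/n$, and let $\eta>0$ be a small constant, to be fixed in Lemma~\ref{number}. Sampling $u_0$ on $n$ equal subintervals of $[-L,L]$ gives $u^n(0)$, with at most $n+1$ jumps and
\begin{equation}\label{init}
TV(u^n(0))\leq V,\qquad \|u^n(0)-u_0\|_{L^1}\leq2VL/n .
\end{equation}
We replace each jump by $N$ fronts without defect, one for each fan of its Riemann solution.

At any time the {\bf mesh} is either off, or on with parameters $(h,T)$ such that $0<h\leq L+T$ and $t\leq T$. The parameter $T$ never decreases. When the mesh is on, put $R(t)=3(L+T)+\Lambda t$. The {\bf $k$-gaps} are the intervals into which the positions of the $k$-fronts cut $(-R(t),R(t))$. The parameters will be chosen in Section~\ref{concl}.

The following rules are applied one at a time, with priority in the order given, until none applies. The fronts then move until some rule applies again.

\begin{enumerate}
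\item {\bf Accurate solver.} If $|d_\alpha|>\eta\eps$, replace $\alpha$ by the $N$ fronts, without defect, of the Riemann problem $(u_\alpha^-,u_\alpha^+)$.

\item {\bf Splitting.} If $\vartheta_\alpha>2\eps$, let $\nu=\lceil\vartheta_\alpha/\eps\rceil$. For $0<i<\nu$, cut the profile at the first point where $\sigma_\alpha=\sigma_\alpha(0)+i\vartheta_\alpha/\nu$. By \eqref{ode} these are contact points. We obtain $\nu$ fronts with inner speed variation at most $\eps$. The last one has the defect $d_\alpha$, and the others have none.

\item {\bf Crossing.} Let $\alpha=(u_l,u_m)$ and $\beta=(u_m,u_r)$ be consecutive fronts at the same position, with families $i=j_\alpha>j=j_\beta$. Replace them by the $j$-front $\beta'=(u_l,u_m')$ and the $i$-front $\alpha'=(u_m',u_r)$, where
\begin{equation}\label{cross}
u_m'=\psi_j(s_\beta+d_\alpha^{\,j};u_l)+d_\beta-d_\beta^{\,i}e_i .
\end{equation}

\item {\bf Merging.} Let $\alpha=(u_l,u_m)$ and $\beta=(u_m,u_r)$ be consecutive $j$-fronts at the same position, with $\dot x_\alpha\geq\dot x_\beta$. Replace them by the $j$-front $\alpha'=(u_l,u_r)$.

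\item {\bf Insertion.} If the mesh is on and a $k$-gap has length at least $2h$, insert a $k$-front with zero jump at its midpoint.
\end{enumerate}

When no rule applies, fronts at the same position have strictly increasing speeds. So no perturbation of the speeds is needed. The rules do not change $u^n(t)$ as an element of $L^1_{loc}$. Fronts with zero jump produce only fronts with zero jump, so all nonzero jumps lie in $|x|\leq L+\Lambda t$.

The estimates below apply to any finite initial sequence of interactions. They will bound its length, and this shows that the scheme is defined for all times.

\subsection{Interaction estimates}

Write $\alpha\prec\beta$ if $\alpha$ precedes $\beta$ in the list. Define $M=\sum|s_\alpha|$, $D=\sum|d_\alpha|$ and
$$
Q=\sum_{\substack{\alpha\prec\beta\\ j_\alpha>j_\beta}}m_\alpha m_\beta
+\sum_{\substack{\alpha\prec\beta\\ j_\alpha=j_\beta}}|d_\alpha||s_\beta|
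+\sum_{j_\alpha=j_\beta}\int_0^{|s_\alpha|}\!\!\int_0^{|s_\beta|}|\sigma_\alpha(\tau)-\sigma_\beta(\tau')|\,d\tau'd\tau .
$$
The last sum runs over all ordered pairs of the same family, including $\alpha=\beta$. As in \cite{GL}, we also set $\Theta=\sum(\vartheta_\alpha/\eps-1)_+$.

Brackets denote the change across an interaction. The {\bf defect production} $P$ starts from $0$ and changes only under rules 3 and 4, by
$$
[P]=|d_{\alpha'}-(d_\alpha-d_\alpha^{\,j}e_j)|\quad\text{(crossing)},\qquad
[P]=|d_{\alpha'}-d_\alpha-d_\beta|\quad\text{(merging)}.
$$
At a crossing, \eqref{cross} gives exactly
\begin{equation}\label{beta}
s_{\beta'}=s_\beta+d_\alpha^{\,j},\qquad d_{\beta'}=d_\beta-d_\beta^{\,i}e_i .
\end{equation}
Hence $[D]\leq[P]$ at every interaction. Finally, we assign two amounts to each interaction:
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|c|c|}
\hline
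Interaction & $a$ & $q$\\ \hline
accurate solver & $|d_\alpha|$ & $0$\\
crossing & $|d_\alpha^{\,j}|+|d_\beta^{\,i}|$ & $m_\alpha m_\beta$\\
merging, $s_\alpha s_\beta\geq0$ & $0$ & $|d_\alpha||s_\beta|+I$\\
merging, $s_\alpha s_\beta<0$ & $\min(|s_\alpha|,|s_\beta|)$ & $|d_\alpha||s_\beta|$\\
splitting, insertion & $0$ & $0$\\ \hline
\end{tabular}
\end{center}
Here $I$ is given by Proposition~\ref{merge} for the state $u_l$ and the strengths $s_\alpha,s_\beta$.

\begin{lemma}\label{local} {\rm (Local estimates.)}
Suppose that $M+D\leq\delta$ before an interaction, with $\delta$ small, and put $E=q+\delta a$. With a constant $C_1$ independent of $\delta$ and $\eta$,
$$
[M+2D]\leq-a+C_1E,\qquad [Q]\leq-q+C_1\delta(a+q),\qquad [P]\leq C_1E .
$$
Moreover $[\Theta]\leq C_1(a+q)/\eps$, with an additional term $C_1\eta$ at a merging.
\end{lemma}

\begin{proof}
All states are $\GO(\delta)$. The potential $Q$ depends only on the ordered list of entries $(j_\alpha,s_\alpha,d_\alpha,\sigma_\alpha)$, and makes sense even if these do not come from matching states. Replacing an entry $(j,s,d,\sigma)$ by $(j,\widetilde s,\widetilde d,\widetilde\sigma)$ changes $Q$ by at most
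\begin{equation}\label{pert}
\GO(\delta)\big(|s-\widetilde s|+|d-\widetilde d|+\|\sigma-\widetilde\sigma\|_{L^1(0,\min(|s|,|\widetilde s|))}\big).
\end{equation}
If $\sigma,\widetilde\sigma$ belong to profiles issuing from $u,\widetilde u$, then by \eqref{L2} the last norm is $\GO(|s-\widetilde s|+|s||u-\widetilde u|)$.

{\it Splitting and insertion.} Here $M$, $D$ and $Q$ are unchanged; for the second sum in $Q$, this is because the defect goes to the last piece. Also $[\Theta]\leq0$.

{\it Accurate solver.} Let $\Psi(\mathbf s)$ be the state reached from $u_\alpha^-$ by fans of strengths $\mathbf s=(s_1,\dots,s_N)$. By \eqref{L1}, the map $\Psi(\mathbf s)-\mathbf s$ has Lipschitz constant $\GO(\delta)$. Since $\Psi(s_\alpha e_{j_\alpha})=u_\alpha^+-d_\alpha$, the outgoing strengths are
$$
\mathbf s=s_\alpha e_{j_\alpha}+d_\alpha+\GO(\delta a).
$$
Thus $[M]\leq a+\GO(\delta a)$ and $[D]=-a$. The strength and the left state of the $j_\alpha$-front change by $\GO(a)$, and the other fronts have strength $\GO(a)$. The bounds on $[Q]$ and $[\Theta]$ follow from \eqref{pert} and \eqref{L3}.

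{\it Crossing.} We have $u_r-u_l=\Delta_i(s_\alpha;u_l)+d_\alpha+\Delta_j(s_\beta;u_m)+d_\beta$. Since $|u_m-u_l|\lesssim m_\alpha$, \eqref{L1} gives
$$
\Delta_j(s_\beta+d_\alpha^{\,j};u_l)=\Delta_j(s_\beta;u_m)+d_\alpha^{\,j}e_j+\GO(E).
$$
Hence, by \eqref{cross},
$$
u_r-u_m'=\Delta_i(s_\alpha;u_l)+d_\beta^{\,i}e_i+d_\alpha-d_\alpha^{\,j}e_j+\GO(E).
$$
Take the $i$-th component, and then apply \eqref{L1} with $|s_\alpha||u_m'-u_l|\lesssim|s_\alpha|(m_\beta+a)\leq E$. We find
$$
s_{\alpha'}=s_\alpha+d_\beta^{\,i}+\GO(E),\qquad d_{\alpha'}=d_\alpha-d_\alpha^{\,j}e_j+\GO(E).
$$
With \eqref{beta}, this gives $[P]\lesssim E$, $[M]\leq a+\GO(E)$ and $[D]\leq-a+\GO(E)$. Exchanging the two entries lowers $Q$ by exactly $q$. Updating them then costs $\GO(\delta)(a+q)$, by \eqref{pert}. The bound on $[\Theta]$ follows from \eqref{L3}.

{\it Merging with $s_\alpha s_\beta\geq0$.} Here $s_{\alpha'}=s_\alpha+s_\beta$. Put $\widetilde u_m=\psi_j(s_\alpha;u_l)=u_m-d_\alpha$. By \eqref{L1} and \eqref{M1},
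$$
u_r=\psi_j(s_\beta;\widetilde u_m)+d_\alpha+d_\beta+\GO(|d_\alpha||s_\beta|)=\psi_j(s_{\alpha'};u_l)+d_\alpha+d_\beta+\GO(q).
$$
So $[M]=0$ and $[D]\leq[P]\lesssim q$. We follow $Q$ in three steps.
\begin{itemize}
\item Replace $\sigma_\beta$ by $\sigma_j(\cdot;s_\beta,\widetilde u_m)$. This costs $\GO(\delta q)$.
\item Replace the two entries by $(j,s_{\alpha'},d_\alpha+d_\beta,\bar\sigma)$. The first sum in $Q$ does not increase, and the second decreases by at least $|d_\alpha||s_\beta|$. In the third, the contribution $I$ of $B\times B$ disappears, and the terms with one variable in $B$ do not increase, by Jensen's inequality. So $Q$ decreases by at least $q$.
\item Pass to the true entry of $\alpha'$. This costs $\GO(\delta q)$, by \eqref{M1} and \eqref{pert}.
\end{itemize}
Finally, since $\sigma_\beta(0)\leq\sigma_\alpha(0)$, the estimates \eqref{L2}, \eqref{L3} and \eqref{M2} give
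$$
\vartheta_{\alpha'}\leq\max(\vartheta_\alpha,\vartheta_\beta)+\GO(|d_\alpha|+q).
$$
As rule 1 has priority, $|d_\alpha|\leq\eta\eps$, and the bound on $[\Theta]$ follows.

{\it Merging with $s_\alpha s_\beta<0$.} Here $[M]=-2a$. Let $\beta_0$ be the stronger of the two fronts, so that $|s_{\alpha'}-s_{\beta_0}|=a$. If $\beta_0=\beta$, then $|u_m-u_l|\lesssim a+|d_\alpha|$. So in both cases $|s_{\beta_0}||u_{\beta_0}^--u_l|\lesssim E$. We use \eqref{L1} to compare $\alpha'$ with $\beta_0$, and the weaker front with a front of zero strength:
$$
\Delta_j(s_{\alpha'};u_l)=\Delta_j(s_\alpha;u_l)+\Delta_j(s_\beta;u_m)+\GO(E).
$$
Thus $[D]\leq[P]\lesssim E$. Replacing the two entries by $(j,s_{\beta_0},d_\alpha+d_\beta,\sigma_{\beta_0})$ lowers $Q$ by at least $q$. Passing to the true entry costs $\GO(\delta)(a+q)$. By \eqref{L3}, $\vartheta_{\alpha'}\leq\vartheta_{\beta_0}+\GO(a+q)$.
\end{proof}

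\begin{proposition}\label{glimm} {\rm (Global estimates.)}
If $V$ is small enough, then whatever the mesh and the value of $\eta$,
$$
M+D\lesssim V,\qquad P\lesssim V^2,\qquad \sum_{\text{interactions}}(a+q)\lesssim V .
$$
\end{proposition}

\begin{proof}
Initially $D=0$, $M\leq C_0V$ and $Q\leq C_0V^2$ for some $C_0\geq1$. Put $\delta=2C_0V$ and
$$
\Upsilon=(C_1+1)\,\delta\,(M+2D)+Q .
$$
For small $V$, Lemma~\ref{local} gives $[\Upsilon]\leq-E/2$ whenever $M+D\leq\delta$ before the interaction. In turn, $\Upsilon\leq\Upsilon(0)$ implies $M+2D\leq C_0V+V/2\leq\delta$. By induction these bounds always hold. Hence $\sum(q+\delta a)\leq2\Upsilon(0)\lesssim V^2$, which gives the last two claims.
\end{proof}

\subsection{Total number of fronts and interactions}

Let $\mathcal N$ be the number of initial fronts plus the number added by rules 1, 2 and 5. Let $\mathcal N_{\rm ins}$ be the number of insertions.

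\begin{lemma}\label{number}
If $\eta$ is small enough, depending on $A$ only, then $\mathcal N\lesssim n+\mathcal N_{\rm ins}$, and there are $\GO(\mathcal N^2)$ interactions.
\end{lemma}

\begin{proof}
Each merging removes a front, so there are at most $\mathcal N$ mergings. Each use of the accurate solver has $a>\eta\eps$, so by Proposition~\ref{glimm} it is used $\GO(n/\eta)$ times.

A splitting lowers $\Theta$ by $\vartheta_\alpha/\eps-1$ and adds $\nu-1\leq2(\vartheta_\alpha/\eps-1)$ fronts. Initially $\Theta\lesssim V/\eps=n$. By Lemma~\ref{local} and Proposition~\ref{glimm}, the total increase of $\Theta$ is at most $\GO(n)+C_1\eta\mathcal N$. Therefore
$$
\mathcal N\leq\GO(n/\eta)+2C_1\eta\,\mathcal N+\mathcal N_{\rm ins},
$$
and we fix $\eta=\min(1,1/(4C_1))$.

Rules 1, 2 and 5 are used at most $\mathcal N$ times in all (rule 1 is never used if $N=1$). To count crossings, consider the pairs $\alpha\prec\beta$ with $j_\alpha>j_\beta$. A crossing removes one such pair, a merging adds none, and each initial or added front contributes at most $\mathcal N$. So there are at most $\mathcal N^2$ crossings.
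\end{proof}

\subsection{Lifetime of the defects}

\begin{lemma}\label{life}
Suppose that the mesh is on, with fixed parameters $(h,T)$, from time $t_0$ to time $t_1$. Then $\GO((L+T)/h)$ insertions occur during this stage. If $t_0<t_1$, then
$$
\int_{t_0}^{t_1}D(t)\,dt\lesssim h\,\big(D(t_0+)+P(t_1-)-P(t_0+)\big).
$$
\end{lemma}

\begin{proof}
Let $G=\sum(g/h-1)_+$, the sum running over the lengths $g$ of the gaps of all families. At the start of the stage, $G\lesssim(L+T)/h$. No rule removes a point from the set of positions of the $k$-fronts. So $G$ does not increase at interactions, and an insertion lowers it by $1$.

By \eqref{basic} and Proposition~\ref{glimm}, the absolute differences between the speeds of consecutive $k$-fronts add up to $\GO(V)$. Including the two ends $\pm R(t)$, we get $\sum|\dot g|\lesssim1$, and so $\dot G\lesssim1/h$ between interactions. This proves the first claim.

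Now let $\alpha$ be a front with $d_\alpha\neq0$. For $k<j_\alpha$, let $\varphi_\alpha^k$ be the distance from $\alpha$ to the first $k$-front after it in the list. For $k>j_\alpha$, let it be the distance to the last $k$-front before it. For $t_0<t<t_1$, all gaps have length at most $2h$, and $R(t)-|x_\alpha|>2h$. So these fronts exist and $\varphi_\alpha^k\leq2h$. Define
$$
W=\sum_\alpha\sum_{k\neq j_\alpha}|d_\alpha^{\,k}|\,\varphi_\alpha^k\ \leq\ 2hD .
$$
Speeds of different families are separated by some $c_0>0$, and $d_\alpha^{\,j_\alpha}=0$. Hence $\dot W\leq-c_0D$ between interactions.

We claim that $[W]\leq2h[P]$ at each interaction. The weights of the fronts not involved do not increase. The accurate solver removes a defect, and a splitting keeps the defect and its weights. At a merging, the weights are common to the incoming and outgoing fronts, and $|d_{\alpha'}-d_\alpha-d_\beta|=[P]$. At a crossing, the weights with $k\neq i,j$ are unchanged. Only $\varphi_\alpha^j$ and $\varphi_\beta^i$ can jump, and the components that they multiply are exactly those handed over: $d_{\beta'}=d_\beta-d_\beta^{\,i}e_i$, and $d_{\alpha'}$ differs from $d_\alpha-d_\alpha^{\,j}e_j$ by a vector of norm $[P]$. This proves the claim. Integrating, we obtain
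$$
c_0\int_{t_0}^{t_1}D\,dt\leq W(t_0+)+2h\big(P(t_1-)-P(t_0+)\big). \qedhere
$$
\end{proof}

\subsection{Conclusion}\label{concl}

\subsubsection*{The mesh for a given final time}

We take $h=(L+T)/n$ on $[0,T]$ and turn the mesh off afterwards. By Lemma~\ref{life} and Proposition~\ref{glimm},
\begin{equation}\label{D1}
\mathcal N_{\rm ins}\lesssim n,\qquad \int_0^TD\,dt\lesssim\frac{V^2(L+T)}{n}.
\end{equation}

\subsubsection*{The mesh for all times}

Put $\omega=V^2/n$ and $T_m=2^mL$, and consider the periods $J_0=[0,L]$ and $J_m=[T_{m-1},T_m]$. At the start of $J_m$, set a counter $y$ to the value $y_m^0=D$ if $D\geq\omega$, and to $y_m^0=0$ otherwise. During $J_m$, add $[P]$ to $y$ at each interaction. Thus $D\leq y+\omega$ and $y\lesssim n\omega$.

While $y<\omega$, the mesh is off. While $2^k\omega\leq y<2^{k+1}\omega$ with $k\geq0$, it is on, with
$$
T=T_m,\qquad h=\frac{T_m}{C_2\,2^k\log(n+1)},
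$$
where $C_2$ is a large constant.

A period contains $\GO(\log(n+1))$ such stages. By Lemma~\ref{life}, each contributes $\GO(h2^k\omega)$ to $\int D\,dt$, so together they contribute $\GO(\omega T_m/C_2)$. We fix $C_2$ so that this is at most $\omega|J_m|/2$. While the mesh is off, $D\leq2\omega$. Hence $\int_{J_m}D\,dt\leq3\omega|J_m|$.

By Lemma~\ref{life} again, $J_m$ contains $\GO(\log(n+1)\,y_m/\omega)$ insertions, where $y_m$ is the final value of the counter. In particular, by Lemma~\ref{number}, every period is completed after finitely many interactions.

If $y_m^0\neq0$, the mesh is on throughout $J_m$, and so $D\leq\omega/2$ at some time in $J_m$. Then $D$ drops by at least $y_m^0/2$ within $J_m$. The total decrease of $D$ is at most its total increase, which is at most $\sup P$. Therefore $\sum_my_m\leq\sum_my_m^0+\sup P\leq3\sup P\lesssim V^2$. We conclude that
\begin{equation}\label{D2}
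\mathcal N_{\rm ins}\lesssim n\log(n+1),\qquad \int_0^tD\,dt'\lesssim\frac{V^2(L+t)}{n}\quad\text{for all }t\geq0 .
\end{equation}

\subsubsection*{Proof of Theorem~\ref{main}}

The bounds on the numbers of fronts and interactions follow from Lemma~\ref{number}, \eqref{D1} and \eqref{D2}. Proposition~\ref{glimm} gives the total variation bound, and hence the Lipschitz continuity in time.

For the error we use the standard formula for Lipschitz semigroups \cite[Theorem~2.9]{Bressan2}:
$$
\|u^n(t)-\Scal_tu^n(0)\|_{L^1}\lesssim\int_0^t\liminf_{\theta\to0+}\frac{\|u^n(t'+\theta)-\Scal_\theta u^n(t')\|_{L^1}}{\theta}\,dt' .
$$
If $t'$ is not an interaction time, the fronts have distinct positions. For small $\theta$, the two functions in the integrand then differ only on the disjoint intervals $|x-x_\alpha|\leq\Lambda\theta$.

Consider one such interval, and replace $u_\alpha^+$ by $u_\alpha^+-d_\alpha$. This changes the traveling jump by $\GO(\theta|d_\alpha|)$ in $L^1$ on the interval. The same holds for the exact Riemann solution, by Lipschitz dependence and finite speed of propagation. After this change, the exact solution is a single fan with speeds in $[\dot x_\alpha,\dot x_\alpha+\vartheta_\alpha]$. It differs from the jump by $\GO(\theta\vartheta_\alpha|s_\alpha|)$.

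Since $\vartheta_\alpha\leq2\eps$, the integrand is $\GO(\eps M+D)$. With \eqref{init}, we obtain
$$
\|u^n(t)-\Scal_tu_0\|_{L^1}\lesssim\frac{VL}{n}+\frac{V^2t}{n}+\int_0^tD\,dt' .
$$
The two error bounds now follow from \eqref{D1} and \eqref{D2}. \qed

\subsection{The orders cannot be improved}

In part 1 of Theorem~\ref{main}, $u^n$ takes $\GO(n)$ values at each time and $\GO(n^2)$ values in all. An elementary argument shows that both numbers are needed.

\begin{proposition}\label{optimal} {\rm (Lower bounds.)}
1. Suppose that $\pi_j^{(1)}(0)\neq0$ for some $j$. For every $L$ and every small $V$ there are data as in Theorem~\ref{main} such that, for all $T\geq0$, every function $w(x)$ with at most $K$ values satisfies
$$
\|w-\Scal_Tu_0\|_{L^1(\RR)}\gtrsim(VL+V^2T)/K .
$$

2. For every system with $N\geq2$ there are smooth, compactly supported data with arbitrarily small variation, and $T,c_*>0$, such that every function $w(t,x)$ with at most $K$ values satisfies
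$$
\int_0^T\|w(t)-\Scal_tu_0\|_{L^1(\RR)}\,dt\geq c_*K^{-1/2}.
$$
\end{proposition}

\begin{proof}
1. Let $U(\tau)$, $0\leq\tau\leq s$, be the integral curve of $\pm r_j$ issuing from $0$ and of length $V$. We choose the sign so that $\lam_j$ increases along it. Consider the Lipschitz simple wave that takes the value $U(\tau)$ at $x=-L+2L\tau/s+t\lam_j(U(\tau))$. At time $T$ we have $dx/d\tau\gtrsim L/s+T$, and the $j$-th component of the solution is $\pm\tau$. The integral over $[0,s]$ of the distance to a set of $K$ points is at least $s^2/(4K)$. Since $s$ is comparable to $V$, the bound follows.

2. Choose $u_0$ so that $u_0'(0)$ is neither zero nor an eigenvector of $A(u_0(0))$. The solution is smooth for a short time, and $\del_xu$ and $\del_tu=-A(u)\del_xu$ are independent at the origin. So $u$ is a bi-Lipschitz embedding of a small square in $t\geq0$. The part of this square where $u$ is within $\kappa$ of one of $K$ given values has area at most $C_*K\kappa^2$. For $\kappa$ a small multiple of $K^{-1/2}$, we thus have $|w-u|\geq\kappa$ on half of the square.
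\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ABCD} \auth{D. Amadori, P. Baiti, A. Corli and E. Dal Santo}, Global weak solutions for a model of two-phase flow with a single interface, arXiv:1408.6209.

\bibitem{AM1} \auth{F. Ancona and A. Marson}, Existence theory by front tracking for general nonlinear hyperbolic systems, Arch. Ration. Mech. Anal. 185 (2007), 287--340.

\bibitem{AM2} \auth{F. Ancona and A. Marson}, Sharp convergence rate of the Glimm scheme for general nonlinear hyperbolic systems, Comm. Math. Phys. 302 (2011), 581--630.

\bibitem{BaM} \auth{E. Baitenov and S. Modena}, The cost functional for hyperbolic systems of conservation laws, arXiv:2611.30664.

\bibitem{BY} \auth{M. Bhatnagar and R. Young}, A convergent front tracking scheme, arXiv:2411.09086.

\bibitem{Bianchini1} \auth{S. Bianchini}, Interaction estimates and Glimm functional for general hyperbolic systems, Discrete Contin. Dyn. Syst. 9 (2003), 133--166.

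\bibitem{Bianchini2} \auth{S. Bianchini}, On the Riemann problem for non-conservative hyperbolic systems, Arch. Ration. Mech. Anal. 166 (2003), 1--26.

\bibitem{BB} \auth{S. Bianchini and A. Bressan}, Vanishing viscosity solutions of nonlinear hyperbolic systems, Ann. of Math. 161 (2005), 223--342.

\bibitem{Bressan1} \auth{A. Bressan}, Global solutions of systems of conservation laws by wave-front tracking, J. Math. Anal. Appl. 170 (1992), 414--432.

\bibitem{Bressan2} \auth{A. Bressan}, {\sl Hyperbolic systems of conservation laws. The one-dimensional Cauchy problem}, Oxford Univ. Press, 2000.

\bibitem{Bressan3} \auth{A. Bressan}, One dimensional hyperbolic conservation laws: past and future, arXiv:2310.16707.

\bibitem{BrM} \auth{A. Bressan and A. Marson}, Error bounds for a deterministic version of the Glimm scheme, Arch. Ration. Mech. Anal. 142 (1998), 155--176.

\bibitem{Dafermos} \auth{C.M. Dafermos}, Polygonal approximations of solutions of the initial value problem for a conservation law, J. Math. Anal. Appl. 38 (1972), 33--41.

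\bibitem{DiPerna} \auth{R.J. DiPerna}, Global existence of solutions to nonlinear hyperbolic systems of conservation laws, J. Differential Equations 20 (1976), 187--212.

\bibitem{GL} \auth{O. Glass and P.G. LeFloch}, Nonlinear hyperbolic systems: nondegenerate flux, inner speed variation, and graph solutions, Arch. Ration. Mech. Anal. 185 (2007), 409--480.

\bibitem{Glimm} \auth{J. Glimm}, Solutions in the large for nonlinear hyperbolic systems of equations, Comm. Pure Appl. Math. 18 (1965), 697--715.

\bibitem{IL} \auth{T. Iguchi and P.G. LeFloch}, Existence theory for hyperbolic systems of conservation laws with general flux-functions, Arch. Ration. Mech. Anal. 168 (2003), 165--244.

\bibitem{Liu} \auth{T.-P. Liu}, Admissible solutions of hyperbolic conservation laws, Mem. Amer. Math. Soc. 30 (1981), no. 240.

\bibitem{Lucier} \auth{B.J. Lucier}, A moving mesh numerical method for hyperbolic conservation laws, Math. Comp. 46 (1986), 59--69.

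\bibitem{MB} \auth{S. Modena and S. Bianchini}, Convergence rate of the Glimm scheme, Bull. Inst. Math. Acad. Sin. (N.S.) 11 (2016), 235--300.

\bibitem{Polya} \auth{G. P\'olya}, On the mean-value theorem corresponding to a given linear homogeneous differential equation, Trans. Amer. Math. Soc. 24 (1922), 312--324.

\bibitem{Risebro} \auth{N.H. Risebro}, A front-tracking alternative to the random choice method, Proc. Amer. Math. Soc. 117 (1993), 1125--1139.

\end{thebibliography}
\end{document}
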